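# The zero-average free field on a torus, its giant component and the cost of breaking it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the level sets of the zero-average Gaussian free field on a discrete torus of side $N$ and dimension $d\ge3$ acquire a giant component exactly at the critical level $h_*$ of $\mathbb Z^d$. The giant is unique and has the density of the infinite cluster. On either side of $h_*$, the largest non-giant component has order $(\log N)^{d/(d-2)}$.

We also find the exact exponential rate of the probability that the giant is too small. It is the value of an optimal partition problem.

## 1. Introduction

Let $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, $d\ge 3$. On $\mathbb T_N$ or on $\mathbb Z^d$, consider the operator and the quadratic form
$$Lu(x)=u(x)-\frac1{2d}\sum_{y\sim x}u(y),\qquad \mathcal E(u)=\sum_x u(x)Lu(x)=\frac1{2d}\sum_e|\nabla u(e)|^2 ,$$
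where $|\nabla u(e)|=|u(x)-u(y)|$ for an edge $e=\{x,y\}$. Write $\bar u=N^{-d}\sum_xu(x)$. The *zero-average Gaussian free field* $\Psi$ is the standard Gaussian vector in the space of functions on $\mathbb T_N$ with $\bar u=0$, equipped with the inner product $\mathcal E(u,v)$. Its covariance $G_N$ is the pseudo-inverse of $L$. We are interested in the sizes $C_1(h)\ge C_2(h)$ of the two largest connected components of $\{\Psi\ge h\}$.

On $\mathbb Z^d$, the free field $\varphi$ has as its covariance the Green function $g$ of simple random walk. Let $\theta(h)$ be the probability that the origin lies in an infinite component of $\{\varphi\ge h\}$. The critical level $h_*=\inf\{h:\theta(h)=0\}$ is finite [13] and positive [6].

In this paper we determine the order of $C_1(h)$ and $C_2(h)$ below $h_*$, and that of $C_1(h)$ above it. The following particular case of Theorem 3 gives the basic picture.

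**Proposition 1.** *If $h<h_*$, then $C_1(h)/N^d\to\theta(h)>0$ and $C_2(h)/N^d\to0$ in probability. If $h>h_*$, then $C_1(h)/N^d\to0$ in probability.*

Our main result, Theorem 5, goes further. For $h<h_*$ and $0<\rho<\theta(h)$, it identifies the constant $J(\rho)$ in
$$P\big(C_1(h)\le\rho N^d\big)=\exp\big(-(J(\rho)+o(1))N^{d-2}\big).$$

The problem on the torus was introduced by Abächerli [1], who coupled $\Psi$ with $\varphi$, up to a small uniform error, in boxes that nearly fill the torus. He deduced that there is no giant component for $h>h_*$, and that there is a component of macroscopic *diameter* for $h<h_*$. The existence and uniqueness of a component of macroscopic *volume* were left open there. The corresponding question has since been answered for random regular graphs and tree-like expanders [2, 4, 5]. We know of no earlier proof for the torus.

On $\mathbb Z^d$ we rely on the sharpness theorem of Duminil-Copin, Goswami, Rodriguez and Severo [7], and on the results of Panagiotis and Severo [12]. To carry over events that are not monotone, we use a comparison of $\Psi$ and $\varphi$ that involves no change of level.

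The closest large deviation results concern disconnection on $\mathbb Z^d$. For the free field they are due to Sznitman [14] and Nitzschner [10], the latter using the solidification estimates of [11]. Variational problems involving the percolation function appear, for random interlacements, in [15]. Our upper bound combines the isoperimetric route to Gaussian large deviations [9] with an extension inequality for the giant component. Inequalities of this type are familiar in homogenization on percolation clusters; see [3].

Section 2 collects the quoted results and some Gaussian estimates. Section 3.1 compares the two fields, Section 3.2 treats the component sizes, and Section 3.3 the large deviations. In Section 4 we examine the rate $J$.

## 2. Preliminaries: comparable Gaussian fields

Lattice distances and diameters are taken in the sup norm. We write $B(x,r)$ for the closed ball and $B_r=B(0,r)$. Positive constants $c,C$ may depend on $d$, the levels and other fixed parameters, but not on the scale, which is always taken large. "With high probability" means with probability tending to one.

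For a level $t$, let $\mathcal U(x,r)$ be the event that

* $\{\varphi\ge t\}\cap B(x,r)$ has a component of diameter at least $r/5$, and
* any two of its components of diameter at least $r/10$ are joined in $\{\varphi\ge t\}\cap B(x,2r)$.

We use two results on $\mathbb Z^d$.

**(A)** (See [7].) *For each $t<h_*$ there is $\kappa>0$ such that $P(\mathcal U(x,r)^c)\le C\exp(-cr^\kappa)$ for all $r\ge1$.*

**(B)** (See [12].) *The function $\theta$ is analytic off $h_*$. For $t\ne h_*$, the component $\mathcal C$ of the origin in $\{\varphi\ge t\}$ satisfies*
$$P(m\le|\mathcal C|<\infty)\le C\exp(-cm^{(d-2)/d}).$$

The last bound follows from the exponential tail of the capacity proved in [12], since $\operatorname{cap}(A)\ge c|A|^{(d-2)/d}$. Note also that $\theta$ is strictly decreasing on $(-\infty,h_*)$. Indeed, for $t'<t<h_*$, with positive probability $\varphi(0)\in[t',t)$ while a neighbour of $0$ is joined to infinity in $\{\varphi\ge t\}\setminus\{0\}$.

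Let $\xi$ be a standard Gaussian vector in a Euclidean space. We have
$$P(\xi\in A)=E\big[1_A(\xi+u)e^{-\langle\xi,u\rangle-\|u\|^2/2}\big],$$
and restricting to $\langle\xi,u\rangle\le0$ gives
$$P(\xi\in A)\ge\big(P(\xi+u\in A)-\tfrac12\big)e^{-\|u\|^2/2}.\tag{1}$$
The Gaussian isoperimetric inequality (see [9]) gives, for $s>0$,
$$P(\xi\in G)\ge\tfrac12\quad\Longrightarrow\quad P(\operatorname{dist}(\xi,G)\ge s)\le\tfrac12e^{-s^2/2}.\tag{2}$$

Call two sequences of laws $\mu_n,\nu_n$ *comparable* if
$$\mu_n(A)\le C\nu_n(A)^c\quad\text{and}\quad\nu_n(A)\le C\mu_n(A)^c$$
for all large $n$ and all events $A$. This relation is transitive and is preserved by measurable maps.

**Lemma 1.** *Let $\mu_n=N(0,I)$ and $\nu_n=N(0,S_n)$ on Euclidean spaces of arbitrary dimensions. Suppose that the eigenvalues of $S_n$ satisfy $\lambda_i\ge1/M$ and $\sum_i|\lambda_i-1|\le M$, for a fixed $M\ge1$. Then $\mu_n$ and $\nu_n$ are comparable.*

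*Proof.* Put $\delta=1/(2+2M)$. For $s=1+\delta$ and for $s=-\delta$,
$$\int\Big(\frac{d\nu_n}{d\mu_n}\Big)^sd\mu_n=\prod_i\lambda_i^{-s/2}\big(1-s+s/\lambda_i\big)^{-1/2}.$$
Each factor is a smooth positive function of $\lambda_i\in[1/M,1+M]$, equal to $1$ at $\lambda_i=1$. The product is therefore at most $\exp(C\sum_i|\lambda_i-1|)$. Hölder's inequality gives both bounds, with $c=\delta/(1+\delta)$. ∎

Fix $0<\alpha<\beta$, and at scale $n$ put $B=B_{\alpha n}$ and $U=B_{\beta n}$. Let $\mathcal H_U$ be the space of functions vanishing off $U$, with inner product $\mathcal E$. Its standard Gaussian vector $\psi$ is the Dirichlet free field, whose covariance is at most $g$ entrywise.

Let $\chi$ equal $1$ on $B$, vanish for $|x|\ge(\alpha+\beta)n/2$, and be linear in $|x|$ in between. If $f$ is harmonic in $U$, then $\mathcal E(f,\chi^2f)=0$. Expanding edge by edge, we get
$$\mathcal E(\chi f)=\frac1{2d}\sum_{\{x,y\}}f(x)f(y)(\chi(x)-\chi(y))^2.$$
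Hence, for a random harmonic $f$,
$$Ef(x)^2\le Cn^{2-d}\ \text{ for } |x|\le\tfrac{\alpha+\beta}2n+1\quad\Longrightarrow\quad E\,\mathcal E(\chi f)\le C'.\tag{3}$$

**Lemma 2.** *Write $\varphi=\psi+f$, where $f$ equals $\varphi$ off $U$ and is harmonic in $U$. Then $E\,\mathcal E(\chi f)\le C$, and the laws of $\varphi|_B$ and $\psi|_B$ are comparable.*

*Proof.* By the Markov property, $\psi$ is a Dirichlet field independent of $f$. Let $X_T$ be the point at which simple random walk leaves $U$. For $x$ as in (3),
$$Ef(x)^2=E[f(x)\varphi(x)]=E_x\,g(X_T,x)\le Cn^{2-d},$$
because $g(x,y)\le C|x-y|^{2-d}$. So (3) applies. On $B$ the field $\varphi$ equals $\psi+\chi f$. The covariance operator of this vector in $\mathcal H_U$ is $I+S$, where $S\ge0$ and $\operatorname{tr}S=E\,\mathcal E(\chi f)$. Now use Lemma 1. ∎

We also need a standard bound on the torus, which we prove for completeness.

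**Lemma 3.** *For fixed $\delta>0$, we have $G_N(x,y)\le CN^{2-d}$ whenever $\operatorname{dist}(x,y)\ge\delta N$.*

*Proof.* We have $G_N=\int_0^\infty(p_t-N^{-d})\,dt$, where $p_t$ is the kernel of $e^{-tL}$. By Fourier expansion,
$$|p_t-N^{-d}|\le N^{-d}\sum_{k\in\mathbb Z^d\setminus\{0\}}e^{-c|k|^2t/N^2},$$
so the times $t\ge N^2$ contribute at most $CN^{2-d}$.

The integral of $p_t(x,y)$ over $t\le N^2$ is the expected time spent up to $N^2$, by the walk on $\mathbb Z^d$, at the lifts $z$ of $y-x$. The walk leaves $B_{|z|/2}$ by time $N^2$ with probability at most $Ce^{-|z|/2N}$, by the exponential maximal inequality with parameter $1/N$. Its expected time at $z$ afterwards is at most $C|z|^{2-d}$. Summing over the lifts gives $CN^{2-d}$. ∎

## 3. The main results and a corollary

The field $\Psi$ satisfies one linear constraint, and $\varphi$ satisfies none. Inside a box that leaves out a fixed fraction of each side of the torus, however, the projection onto zero average cannot be told from a bounded invertible map. This gives the local structure of the level sets. The constraint reappears in the large deviations, where the field cannot be lowered everywhere at once.

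### 3.1. The two fields in a macroscopic box

Using a rank-one reflection to move the linear constraint of a projected Gaussian process onto a chosen set is a device of Khmaladze [8, Section 3.2]. The reflection below is oblique, and the chosen set lies outside the box.

**Theorem 2.** *For every $0<\alpha<1/2$, the laws of $\Psi$ and $\varphi$ restricted to $B_{\alpha N}$ are comparable.*

*Proof.* Take $n=N$ and $\alpha<\beta<1/2$, and regard $U$ as a subset of $\mathbb T_N$. Write $\Psi=\psi+f$, where $f$ equals $\Psi$ off $U$ and is harmonic in $U$.

For $u\in\mathcal H_U$, the variable $\mathcal E(\psi,u)=\mathcal E(\Psi,u)$ has variance $\mathcal E(u)$. Thus $\psi$ is a Dirichlet field. The covariances of this variable with $\Psi(x)$, $\psi(x)$ and $\bar\psi$ are $u(x)-\bar u$, $u(x)$ and $\bar u$, respectively. Therefore $F=f+\bar\psi$ is independent of $\psi$. It is harmonic in $U$, and
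$$\Psi=\psi-\bar\psi+F.$$
For $x$ as in (3), independence and Lemma 3 give
$$EF(x)^2=E[F(x)\Psi(x)]\le E_x\,G_N(X_T,x)+N^{-d}\sum_{y\in U}g(x,y)\le CN^{2-d}.$$
Hence $E\,\mathcal E(\chi F)\le C$.

Put $\eta=\chi+\lambda\chi(1-\chi)$, with $\lambda$ chosen so that $\bar\eta=2$. The number $\lambda$ is bounded, so $\mathcal E(\eta)\le CN^{d-2}$. On $\mathcal H_U$ define
$$Ku=u-\bar u\,\eta .$$
Then $K^2=I$. Poincaré's inequality gives $\bar u^2\le CN^{2-d}\mathcal E(u)$, so $K=K^{-1}$ has bounded norm.

Since $\eta=\chi=1$ on $B$, the field $\Psi$ coincides there with $K\psi+\chi F$. The covariance operator of this vector is $KK^*+S$, with $S\ge0$ and $\operatorname{tr}S\le C$. Moreover $KK^*\ge cI$, and $KK^*-I$ has bounded norm and rank at most two. By Lemma 1, $\Psi|_B$ is comparable with $\psi|_B$. Lemma 2 completes the proof. ∎

We use the theorem with $\alpha=1/4$. By translation invariance, the box may be centred anywhere.

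### 3.2. The sizes of the components

Put $R=\lfloor\sqrt N\rfloor$. Let $V^t$ be the set of vertices $x\in\mathbb T_N$ that are joined in $\{\Psi\ge t\}$ to a vertex at distance $R$ from $x$. Let $\mathbb T=(\mathbb R/\mathbb Z)^d$.

**Lemma 4.** *For every $t$ and every cube $Q\subset\mathbb T$,*
$$N^{-d}|V^t\cap NQ|\to\theta(t)|Q|\quad\text{in probability.}$$
*If $t>h_*$, then $V^t$ is empty with high probability.*

*Proof.* We may assume that $Q$ has side at most $1/4$. The count then depends only on the field in a ball of radius $N/4$, so by Theorem 2 it is enough to consider $\varphi$. The field $\varphi$ is mixing, and the mean ergodic theorem gives the stated limit for the vertices joined to infinity. The probability of being joined to distance $R$ but not to infinity tends to zero. This proves the first claim.

For $t>h_*$, Theorem 2 and (B) give $P(x\in V^t)\le C\exp(-cR^{(d-2)/d})$. A union bound proves the second claim. ∎

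The next lemma says that $V^t$ is connected, and that functions on it extend to the torus with only a loss in the integrability of the gradient.

**Lemma 5.** *Let $t<h_*$.*

(i) *With high probability, $V^t$ is a single component of $\{\Psi\ge t\}$.*

(ii) *Let $\pi$ send each vertex to a nearest point of $V^t$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for large $N$ and with probability at least $1-\varepsilon$, all functions $v:V^t\to\mathbb R$ satisfy*
$$N^{-d}\sum_e\big|N\nabla(v\circ\pi)(e)\big|^{3/2}\le C_\varepsilon\Big(N^{2-d}\sum_{e\subset V^t}|\nabla v(e)|^2\Big)^{3/4}.\tag{4}$$

*Proof.* Let $r_x$ be the least positive integer such that $\mathcal U(x,r)$, now defined for $\Psi$, holds for all integers $r\in[r_x,N/10]$. By (A) and Theorem 2,
$$P(r_x>r)\le C\exp(-cr^\kappa).\tag{5}$$
So with high probability $r_x\le R$ for all $x$. We work on this event.

(i) For $r\in[r_x,N/10]$, choose a connected set $A(x,r)\subset\{\Psi\ge t\}\cap B(x,r)$ of diameter at least $r/5$. When $r+1\le N/10$, the event $\mathcal U(x,r+1)$ joins $A(x,r)$ to $A(x,r+1)$. For $y\sim x$, the event $\mathcal U(x,R+1)$ joins $A(x,R)$ to $A(y,R)$. All these sets therefore lie in one component $\mathcal K$, which meets every ball $B(x,r_x)$.

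In particular, $\mathcal K$ is contained in no ball of radius $N/10$, and so $\mathcal K\subset V^t$. Conversely, if $x\in V^t$, then $\mathcal U(x,R)$ joins $x$ to $A(x,R)$. Hence $\mathcal K=V^t$.

(ii) Let $y\sim x$ and put $r=2r_x+4$. Both $\pi x$ and $\pi y$ lie in $B(x,r/2)$, and their components in $\{\Psi\ge t\}\cap B(x,r)$ reach the boundary of that ball. By $\mathcal U(x,r)$, they are joined by a simple path in $V^t\cap B(x,12r_x)$. This path has at most $Cr_x^d$ edges.

Apply Hölder's inequality along each such path, and then to the sum over edges. With
$$M(e)=\sum_xr_x^d\,1\{e\subset B(x,12r_x)\},$$
we obtain
$$\sum_e|\nabla(v\circ\pi)(e)|^{3/2}\le C\sum_{e\subset V^t}M(e)|\nabla v(e)|^{3/2}\le C\Big(\sum_eM(e)^4\Big)^{1/4}\Big(\sum_{e\subset V^t}|\nabla v(e)|^2\Big)^{3/4}.$$
Minkowski's inequality and (5) give $EM(e)^4\le C$. Markov's inequality for $\sum_eM(e)^4$ now yields (4). ∎

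**Theorem 3.** *Put $m_N=(\log N)^{d/(d-2)}$.*

(i) *If $h<h_*$, then $C_1(h)/N^d\to\theta(h)$ in probability, and $cm_N\le C_2(h)\le Cm_N$ with high probability.*

(ii) *If $h>h_*$, then $cm_N\le C_1(h)\le Cm_N$ with high probability.*

*Proof.* By Lemmas 4 and 5, with high probability $V^h$ is a single component of density $\theta(h)+o(1)$ in case (i), and is empty in case (ii). It remains to estimate the largest component outside $V^h$.

The event that $x\notin V^h$ and the component of $x$ has at least $m$ vertices depends only on the field in $B(x,R)$. By (B) and Theorem 2, its probability is at most $C\exp(-cm^{(d-2)/d})$. Taking $m$ to be a large multiple of $m_N$ and summing over $x$ proves the upper bounds.

For the lower bounds we work on $\mathbb Z^d$. Fix $h_1<h_*<h_2$. For an integer $\ell$, let $D$ be the set of fields whose level set above $h$ has a component contained in $B_{7\ell-1}$ with at least $\theta(h_1)\ell^d$ vertices. This event depends only on the field in $B_{7\ell}$. Define
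$$u=h-h_1\ \text{ on }B_{4\ell},\qquad u=h-h_2\ \text{ for }5\ell\le|x|\le7\ell,\qquad u=0\ \text{ for }|x|\ge8\ell,$$
and interpolate linearly in $|x|$. Then $\mathcal E(u)\le C\ell^{d-2}$.

We claim that $P(\varphi+u\in D)\to1$ as $\ell\to\infty$. By the ergodic theorem, with high probability at least $\theta(h_1)\ell^d$ vertices of $B_\ell$ are joined to infinity in $\{\varphi\ge h_1\}$. By (A) at radius $2\ell$, they are joined to each other within $B_{4\ell}$. By (B), with high probability no vertex with $|x|=6\ell$ is joined to distance $\ell$ in $\{\varphi\ge h_2\}$. So the resulting component of $\{\varphi+u\ge h\}$ does not reach $|x|=7\ell$, which proves the claim.

Lemma 2, with $n=\ell$, $\alpha=7$ and $\beta=9$, now gives $P(\psi+u\in D)\to1$. By (1), there is a constant $C_0$ such that, for large $\ell$,
$$P(\psi+v\in D)\ge\exp(-C_0\ell^{d-2})\quad\text{for all }v\in\mathcal H_U\text{ with }\mathcal E(v)\le\ell^{d-2}.\tag{6}$$

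Take $\ell=\lfloor(C_0^{-1}\log N)^{1/(d-2)}\rfloor$ and consider the boxes $B(x_j,9\ell)$ with $x_j\in20\ell\mathbb Z^d\cap B_{N/8}$. There are at least $N^{d-1}$ of them. Given $\varphi$ outside these boxes, the fields inside are $\psi_j+f_j$, with independent Dirichlet fields $\psi_j$.

By Lemma 2 and Markov's inequality, with high probability at least half of the boxes satisfy $\mathcal E(\chi_jf_j)\le\ell^{d-2}$. By (6), in each of these the translate of $D$ occurs with conditional probability at least $1/N$, independently. So with high probability some translate occurs. Theorem 2 carries this conclusion to the torus. ∎

Since $h_*>0$ and $-\Psi$ has the law of $\Psi$, we obtain the following description of the sign clusters.

**Corollary 4.** *With high probability, $\Psi$ has exactly two macroscopic sign clusters, one positive and one negative. Each has $(\theta(0)+o(1))N^d$ vertices, and the third largest has order $(\log N)^{d/(d-2)}$.*

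**Remark.** At $h=h_*$, Lemma 4 gives $C_1(h_*)\le(\theta(h_*)+o(1))N^d$ with high probability. We prove nothing more about the critical level.

### 3.3. The cost of breaking the giant

Fix $h<h_*$ and put $a=h_*-h$. Define
$$\vartheta(s)=\theta(h_*-s)\ \text{ for }s>0,\qquad \vartheta(s)=0\ \text{ for }s\le0.$$
This function is continuous and strictly increasing on $(0,\infty)$. We do not need to know whether it is continuous at $0$.

Call a finite family of nonnegative functions $w_k\in H^1(\mathbb T)$ *$\rho$-admissible* if
$$w_kw_l=0\ \text{ a.e. for }k\ne l,\qquad\sum_k\int w_k=a,\qquad\int\vartheta(w_k)\le\rho\ \text{ for every }k.$$
Put
$$J(\rho)=\inf\frac1{4d}\sum_k\int_{\mathbb T}|\nabla w_k|^2,\tag{7}$$
the infimum being over all $\rho$-admissible families. Here $w_k$ describes how far the $k$th region is from criticality, and $\int\vartheta(w_k)$ is the density of its largest component. The condition on $\sum_k\int w_k$ expresses the zero average.

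**Theorem 5.** *For $h<h_*$ and $0<\rho<\theta(h)$,*
$$\lim_{N\to\infty}N^{2-d}\log P\big(C_1(h)\le\rho N^d\big)=-J(\rho).$$

We identify a function on $\mathbb T_N$ with the step function on the cells $(x+[0,1)^d)/N$ of $\mathbb T$. We use the discrete Rellich theorem in the following form. If $p>1$, and both $\bar v_N$ and $N^{-d}\sum_e|N\nabla v_N(e)|^p$ are bounded, then a subsequence converges in $L^p$ to some $v\in W^{1,p}(\mathbb T)$. Along it, the difference quotients converge weakly in $L^p$ to $\nabla v$.

*Proof of Theorem 5.* Let $A_N$ be the set of zero-average fields for which $C_1(h)\le\rho N^d$.

**Upper bound.** Suppose that $P(A_N)\ge\exp(-IN^{d-2})$ along a subsequence, for some $I>0$. We must show that $J(\rho)\le I$.

For $s>0$ write $\mathcal K^s=V^{h_*-s}$. These sets increase with $s$. There are events $\mathcal G_N$ with $P(\mathcal G_N)\ge1/2$ such that, along any sequence of fields $\omega_N\in\mathcal G_N$ and for every rational $s>0$:

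(a) inequality (4) holds for $\mathcal K^s$ and all large $N$, with a constant independent of $N$;

(b) $1_{\mathcal K^s}$ converges weakly-$*$ in $L^\infty(\mathbb T)$ to the constant $\vartheta(s)>0$.

To construct them, enumerate the positive rationals and apply Lemma 5 to the $j$th with $\varepsilon=2^{-j-2}$. Impose (4) for the first $j_N$ rationals. For these, impose also the limit in Lemma 4, within $1/j_N$, on the first $j_N$ dyadic cubes. It suffices to let $j_N\to\infty$ slowly enough.

By (2), there are $\omega_N\in\mathcal G_N$ and zero-average functions $u_N$ with
$$\omega_N+u_N\in A_N,\qquad\mathcal E(u_N)\le2IN^{d-2}.$$
From now on, $\mathcal K^s$ refers to $\omega_N$. Along a further subsequence, $W_N=u_N+a$ converges in $L^2$ to some $W\in H^1(\mathbb T)$, and
$$\int W=a,\qquad\frac1{4d}\int|\nabla W|^2\le I.\tag{8}$$

Each component of $\{\omega_N+u_N\ge h\}$ has at most $\rho N^d$ vertices. Merge the components into groups for as long as this bound can be kept. At most one of the resulting groups has $\rho N^d/2$ vertices or fewer. Allowing empty groups, we obtain $S_1,\dots,S_q$, where $q=\lfloor2/\rho\rfloor+1$. For rational $s>0$ define
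$$v^s_{k,N}=(W_N-s)_+1_{S_k}\quad\text{on }\mathcal K^s,$$
and extend this function to the torus by the nearest-point map of $\mathcal K^s$.

If $x\in\mathcal K^s$ and $W_N(x)>s$, then $\omega_N(x)+u_N(x)>h$. So two adjacent vertices of this kind belong to the same group. It follows that
$$|\nabla v^s_{k,N}(e)|\le|\nabla W_N(e)|\quad\text{for every edge }e\subset\mathcal K^s.$$
By (a), the extensions have bounded difference quotients in $L^{3/2}$. Their averages are bounded too, by Poincaré's inequality, because $v^s_{k,N}\le|W_N|$ on a set of positive density. After a diagonal extraction, $v^s_{k,N}\to v^s_k$ in $L^{3/2}$ for all $k$ and all rational $s>0$, with $v_k^s\in W^{1,3/2}(\mathbb T)$.

On $\mathcal K^s$, for $k\ne l$ and rational $s'>s$, the discrete functions satisfy the analogues of
$$\sum_kv^s_k=(W-s)_+,\qquad\min(v_k^s,v_l^s)=0,\qquad v_k^{s'}=(v_k^s-s'+s)_+.\tag{9}$$
If $F_N\to F$ in $L^1$ and $F_N=0$ on $\mathcal K^s$, then (b) gives $\vartheta(s)\int|F|=0$. Hence the identities (9) hold almost everywhere on $\mathbb T$.

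The gradient of a Sobolev function vanishes a.e. on its zero set. So (9) implies
$$\nabla v_k^s=1\{v_k^s>0\}\nabla W,$$
which restores square integrability. As $s\downarrow0$, the functions $v_k^s$ increase to functions $w_k\in H^1(\mathbb T)$ satisfying
$$v_k^s=(w_k-s)_+,\quad w_kw_l=0\ (k\ne l),\quad\sum_kw_k=W_+,\quad\sum_k\int|\nabla w_k|^2\le\int|\nabla W|^2.\tag{10}$$

It remains to bound $\int\vartheta(w_k)$. Take rationals $0<s_1<\dots<s_m$, and put $s_0=0$ and $\mathcal K^{s_0}=\emptyset$. The group $S_k$ contains the disjoint sets
$$\{x\in\mathcal K^{s_j}\setminus\mathcal K^{s_{j-1}}:v^{s_j}_{k,N}(x)>0\},\qquad j=1,\dots,m.$$
Use $1\{v>0\}\ge\min(1,v/\varepsilon)$ and (b), and then let $\varepsilon\downarrow0$. This gives
$$\rho\ge\sum_j\big(\vartheta(s_j)-\vartheta(s_{j-1})\big)\,|\{w_k>s_j\}|.$$
As the points $s_j$ exhaust the positive rationals, the right-hand side increases to $\int\vartheta(w_k)$.

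Finally, $\int W_+\ge a$. After multiplication by $a/\int W_+\le1$, the family $(w_k)$ is therefore $\rho$-admissible. By (8) and (10), $J(\rho)\le I$.

**Lower bound.** Take a $\rho$-admissible family $w_1,\dots,w_q$ and put $w=\sum_kw_k$. We modify it, at arbitrarily small cost, so that the regions are separated by strictly subcritical gaps.

We first set aside a small ball to absorb changes in the average. Let $D_r\subset\mathbb T$ be a Euclidean ball of radius $r$ with a fixed centre. Let $0\le\zeta\le1$ vanish on $D_r$, equal $1$ off $D_{2r}$, and satisfy $|\nabla\zeta|\le1/r$. Let $b\ge0$ be smooth and supported in $D_{r/2}$, with $\int b=1$ and $\int|\nabla b|^2\le Cr^{-d-2}$. By Hölder's inequality and the Sobolev embedding,
$$r^{-2}\int_{D_{2r}}w^2\le C\Big(\int_{D_{2r}}w^{2d/(d-2)}\Big)^{(d-2)/d}\to0\qquad(r\to0).$$
Hence $\zeta w_k\to w_k$ in $H^1$. By Cauchy–Schwarz, the lost integral $\mu=\int(1-\zeta)w$ also satisfies $\mu^2\int|\nabla b|^2\to0$. Fix a small $r$, with $|D_r|<\rho$.

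Let $y_k$ be the mollification of $\zeta w_k$ at scale $\varepsilon<r/4$. For $\delta>0$ put
$$z_k=\Big(y_k-\sum_{l\ne k}y_l-\delta\Big)_+,\qquad W=\sum_kz_k+\mu'b-\delta,$$
where $\mu'$ is chosen so that $\int W=a$. The function $W$ is Lipschitz. The supports $Z_0$ of $b$ and $Z_k$ of $z_k$ are pairwise disjoint compact sets, and $W=-\delta$ outside their union.

As $\varepsilon\to0$ and then $\delta\to0$, we have $z_k\to\zeta w_k$ in $H^1$ and $\mu'\to\mu$. Also $y_k\to\zeta w_k\le w_k$ a.e. For fixed $\delta$, strict monotonicity of $\vartheta$ therefore gives
$$\limsup_{\varepsilon\to0}\int\vartheta(z_k)\le\int\vartheta(w_k-\delta/2)<\rho.$$
So we can fix $r,\delta,\varepsilon$ such that $\int|\nabla W|^2$ is as close as we wish to $\sum_k\int|\nabla w_k|^2$, and $\int\vartheta(z_k)<\rho$ for all $k$.

Let $W_N$ be the cell averages of $W$ and put $u_N=W_N-a$. Then $\bar u_N=0$, and Jensen's inequality gives
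$$\tfrac12\mathcal E(u_N)\le\frac{N^{d-2}}{4d}\int|\nabla W|^2.$$
By (1), it is now enough to show that $\Psi+u_N\in A_N$ with high probability. The level set in question is $\{\Psi\ge h_*-W_N\}$.

Divide $\mathbb T$ into equal cubes, independent of $N$, on each of which $W$ oscillates by at most $\delta/4$. If the cubes are small enough, each $Z_k$ has a neighbourhood $Z_k'$ made of cubes, these neighbourhoods are at positive distance from each other, and $Z_0'\subset D_r$.

Consider a component with more than $(2R+1)^d$ vertices; smaller components have size $o(N^d)$. Each of its vertices $x$ is joined to distance $R$. If $x/N$ lies in no $Z_k'$, then $W_N=-\delta$ on $B(x,R)$, and so $x\in V^{h_*+\delta}$. This set is empty with high probability, in which case the component lies in a single set $NZ_k'$.

If $k=0$, it has at most $(|D_r|+o(1))N^d$ vertices. If $k\ge1$, then for each cube $Q\subset Z_k'$ its vertices in $NQ$ belong to $V^{t_Q}$, where
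$$t_Q=h_*-\inf_QW-\delta/2.$$
On $Z_k'$ we have $W=z_k-\delta$. By Lemma 4, with high probability the density of the component is at most $o(1)$ plus
$$\sum_{Q\subset Z_k'}|Q|\,\theta(t_Q)\le\int\theta(h_*-z_k+\delta/2)\le\int\vartheta(z_k)<\rho .$$
Thus $\Psi+u_N\in A_N$ with high probability. Taking the infimum over admissible families completes the proof. ∎

## 4. Some properties of the rate

**Proposition 6.** *For $0<\rho<\theta(h)$ we have $0<J(\rho)<\infty$. For small $\rho$,*
$$c\rho^{-2/d}\le J(\rho)\le C\rho^{-2/d}.$$

*Proof.* Divide $\mathbb T$ into $m^d$ equal cubes, where $m=\lceil\rho^{-1/d}\rceil$. In each, place a rescaled copy of a fixed nonnegative bump with average $a$ over the cube. This family is admissible and has energy at most $Cm^2$.

For the lower bounds, let $v\in H^1(\mathbb T)$ vanish on at least half of $\mathbb T$. The Sobolev–Poincaré and Hölder inequalities give
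$$\int v^2\le C|\{v\ne0\}|^{2/d}\int|\nabla v|^2.\tag{11}$$

Suppose there are admissible families whose energies tend to zero. Their sums tend to the constant $a$ in $L^2$. All members of a family but at most one vanish on half of $\mathbb T$, and by (11) the sum of those members tends to zero in $L^2$. The remaining member therefore tends to $a$. This forces $\rho\ge\vartheta(a)=\theta(h)$, a contradiction. So $J(\rho)>0$.

Finally, given an admissible family, put $v_k=(w_k-a/2)_+$. Each $v_k$ is nonzero on a set of measure at most $\rho/\vartheta(a/2)$, and
$$\sum_k\int v_k^2\ge\Big(\sum_k\int v_k\Big)^2\ge a^2/4.$$
For small $\rho$, summing (11) over $k$ gives $J(\rho)\ge c\rho^{-2/d}$. ∎

The divergence of $J$ at zero is an effect of the zero average. In a box of side $N$ in $\mathbb Z^d$, one can lower $\varphi$ everywhere by a constant larger than $a$. By (1) and (B), this removes all macroscopic components at a cost $O(N^{d-2})$ that does not depend on $\rho$. On the torus, some part of space must remain supercritical, and it has to be cut into smaller and smaller pieces. We have not determined the optimal shapes in (7).
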